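\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[letterpaper]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\sys}{\mathcal{S}}
\newcommand{\aut}{\mathcal{A}}
\newcommand{\core}{\mathrm{core}}
\newcommand{\fib}{\mathbf{f}}
\newcommand{\cod}{\mathbf{c}}
\newcommand{\bk}[1]{\langle #1\rangle}

\title{Word equations with unknowns in their regular constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that decides the solvability of word equations with regular constraints when the constraints may themselves contain unknowns, as in $x\in\{y,z\}^*$. As an application we solve equations in free groups with unknown subgroups of bounded rank. We also show that the problem becomes undecidable if the constraints may use prefixes of unknowns, or if they are evaluated with free cancellation.
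\end{abstract}

\section{Introduction}

Makanin's algorithm for word equations \cite{Makanin77} was extended by Schulz \cite{Schulz} to unknowns that are confined to regular languages. These languages are fixed in advance. In this paper we determine what happens when they may depend on the unknowns, as in
\[ x\in y^*,\qquad x\in\{y,z\}^*,\qquad x\in (ya\cup bz)^*y. \]
Such a constraint stands for infinitely many equations, in which $y$ occurs unboundedly often. We know of no earlier decision procedure, even for word equations with constraints of the first kind.

\begin{mainthm}\label{thm:A}
There is an algorithm that decides whether a finite set of word equations and constraints $x\in L(\aut)$ has a solution, where each $\aut$ is a nondeterministic finite automaton whose edges are labelled by letters and by unknowns.
\end{mainthm}

We prove a version with involution, Theorem \ref{thm:main}. It has the following consequence, in which subgroups are treated as unknowns.

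\begin{mainthm}\label{thm:B}
Let $F$ be a finitely generated free group. The truth of sentences
\[ \exists H_1\cdots\exists H_q\ \exists x_1\cdots\exists x_n\ \Theta \]
is decidable. Here the $x_i$ range over $F$, each $H_i$ ranges over the subgroups of rank at most a given $k_i$, and $\Theta$ is a Boolean combination of conditions
\[ u=1,\qquad u\in R,\qquad u\in H_i,\qquad H_i\leq H_j,\qquad u\in\bk{v,w}, \]
where $u,v,w$ are group words in the $x_i$ and constants, and $R\subset F$ is a given rational subset.
\end{mainthm}

Two slight strengthenings of Theorem \ref{thm:A} are false. In the first, the labels along a path are allowed to cancel.

\begin{mainthm}\label{thm:C}
In a nonabelian free group, solvability is undecidable for finite sets of conditions ``$u$ lies in the submonoid generated by $v_1,\ldots,v_k$'', where $u$ and the $v_i$ are group words in unknowns and constants.
\end{mainthm}

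In the second there is no cancellation, but an edge may read only part of an unknown. A \emph{prefix edge} has a label $y/R$, with $y$ an unknown and $R$ a fixed regular language. It reads any word $z$ such that the value of $y$ lies in $zR$.

\begin{mainthm}\label{thm:D}
If prefix edges are allowed, the problem of Theorem \ref{thm:A} is undecidable over a two-letter alphabet.
\end{mainthm}

We now place these results among earlier work. Over a one-letter alphabet, $x\in y^*$ says that $|y|$ divides $|x|$. Theorem \ref{thm:A} is therefore a common extension of Schulz's theorem and of the theorem of Bel'tyukov \cite{Beltyukov} and Lipshitz \cite{Lipshitz} on addition and divisibility, and its proof uses both. Haase, Kreutzer, Ouaknine and Worrell \cite{HKOW} applied the latter theorem to one-counter automata with integer parameters.

Many other extensions of word equations are undecidable; see \cite{DGHMN} and the survey \cite{Ciobanu}. B\"uchi and Senger \cite{BS} proved this for letter counts. For length constraints it was proved very recently; see Gambhir \cite{Gambhir} and Mansutti and Starchak \cite{MS}, who also report a proof by Li. Theorem \ref{thm:D} is proved by showing that prefix edges can count, and the proof ends with the usual encoding of multiplication by letter counts.

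Word equations and divisibility already meet in the work of Degtyarev, Matiyasevich and Voronkov \cite{DMV} and of Gurevich and Voronkov \cite{GV} on monadic rigid unification. Its directed version, rigid reachability \cite{CGJV}, concerns rewriting one end of a word by rules that contain unknowns. We do not settle monadic rigid reachability in general, but we obtain the finite-turn case of the corresponding pushdown problem.

\begin{cor}
Suppose we are given $k$ and finitely many reachability questions for pushdown systems whose instructions push or pop unknown words. It is decidable whether some values of the unknowns make all of them true, by runs that alternate between pushing and popping at most $k$ times.
\end{cor}

\begin{proof}
Guess the control state, and introduce an unknown for the stack, at each alternation. Consecutive stacks satisfy $x'=xz$ or $x=x'z$, where $z$ is subject to a constraint as in Theorem \ref{thm:A}.
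\end{proof}

\subsection{Outline of the paper}

The rest of this section states the main result and proves Theorems \ref{thm:B} and \ref{thm:C}.

In Section \ref{sec:blocks} we cut a solution at the occurrences of a chosen word, and show that the resulting blocks solve a new system of bounded size. Cutting by local context and identifying blocks with equal transitions are familiar from \cite{Plandowski,DJP}. What is needed here is control of the edges of the automaton that straddle a cut.

We use this construction twice. In Section \ref{sec:period} we cut along a period. This bounds the exponent of periodicity of a shortest solution, as in Bulitko's lemma \cite{Bulitko}. In Section \ref{sec:elim} we cut at the longest word that labels an edge, and find a solution that uses this edge boundedly often. The edge can then be removed.

Sections \ref{sec:fib} and \ref{sec:counter} prove Theorem \ref{thm:D} and are independent of the others. They use the self-similarity of the golden rotation to store a counter in the scale at which a word is being cut.

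\subsection{Systems with parameters}

Let $A$ be a finite alphabet with a fixed point free involution $a\mapsto\bar a$. We extend the involution to words by $\overline{uv}=\bar v\bar u$. A word is \emph{reduced} if it has no factor $a\bar a$. A nonempty reduced word $w$ never equals $\bar w$. Positions are numbered from $0$, and $w[i,j)$ is the factor occupying positions $i,\ldots,j-1$.

\begin{defn}
A \emph{system} $\sys$ over $A$ consists of the following finite data:
\begin{enumerate}[(i)]
\item a set of unknowns, which come in pairs $x,\bar x$;
\item a directed graph $\Gamma$, each edge of which is labelled by a letter, the empty word, or an unknown;
\item \emph{equations} $x=yz$, and \emph{constraints} $x\in L(s,t)$ with $s,t$ vertices of $\Gamma$.
\end{enumerate}
An unknown $y$ is a \emph{parameter} if $y$ or $\bar y$ labels an edge.

A \emph{solution} assigns a word $\sigma(x)$ to each unknown, with $\sigma(\bar x)=\overline{\sigma(x)}$, so that the equations hold and each constraint $x\in L(s,t)$ has an \emph{accepting path}. This is a path from $s$ to $t$ that spells $\sigma(x)$ once the parameters are replaced by their values. No cancellation is performed.
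\end{defn}

Equations of any other shape, with constants, are brought to this form by adding unknowns and constraints. This adds no parameters. The \emph{size} of a system is its total number of letters, unknowns, vertices, edges, equations and constraints. Up to renaming, the systems of a given size form a finite computable list.

A system is \emph{reduced} if its constraints include, for each unknown, the requirement that its value be a reduced word.

\subsection{The main result}

\begin{thm}\label{thm:main}
There is an algorithm that decides whether a reduced system has a solution.
\end{thm}

The proof is completed in Section \ref{sec:algorithm}. To obtain Theorem \ref{thm:A}, adjoin formal inverses to the alphabet and confine the original unknowns to the original letters. We rely on two known results.

\begin{thm}[Diekert, Guti\'errez and Hagenah \cite{DGH}]\label{thm:DGH}
Solvability of equations with regular constraints in a free monoid with involution is decidable. In particular it is decidable for systems without parameters.
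\end{thm}

\begin{thm}[Bel'tyukov \cite{Beltyukov}, Lipshitz \cite{Lipshitz}]\label{thm:BL}
The existential theory of $(\N;0,1,+,\leq,\mid\,)$ is decidable.
\end{thm}

Constraints that involve parameters occur only positively in Theorem \ref{thm:main}. Negations are allowed in Theorem \ref{thm:B} because the graphs that arise there are deterministic. We make no attempt to optimize running times.

\subsection{Unknown subgroups of free groups}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We translate the sentence into a finite disjunction of reduced systems, representing elements of $F$ by reduced words.

Equations, inequations and rational constraints are treated as in \cite{DGH}. After introducing unknowns for subwords, every group equation has the form $xyz=1$. This holds if and only if $x=p\bar q$, $y=q\bar r$ and $z=r\bar p$ as words, for some $p,q,r$. By Benois' theorem \cite{Benois}, the reduced words representing a rational subset, or its complement, form a computable regular language.

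Represent a subgroup $H$ of rank at most $k$ by its Stallings graph \cite{Stallings}, and suppress the vertices of valence two other than the base point $o$. There are finitely many possible underlying graphs. Guess one, and label each edge by a new unknown and its reverse by the barred unknown. Guess the first letter of each label, so that the edges leaving any vertex have distinct first letters. Conversely, every such labelling by reduced words defines a subgroup of rank at most $k$. A spanning tree gives a basis of it, written explicitly in the labels.

A reduced word $x$ lies in $H$ if and only if $x\in L(o,o)$. The labels leaving a vertex form a prefix code. Hence $x\notin H$ if and only if $x=x_1x_2$, with $x_1\in L(o,v)$ for some vertex $v$, and one of the following holds:
\begin{itemize}
\item $x_2$ is empty and $v\neq o$;
\item $x_2$ is nonempty and no label leaving $v$ is a prefix of $x_2$.
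\end{itemize}
A word $y$ fails to be a prefix of $x_2$ exactly when $x_2$ is a proper prefix of $y$ or the two words have a mismatch. Both alternatives are finite disjunctions of equations. The condition $H_i\leq H_j$ and its negation are tested on the basis of $H_i$.

It remains to treat $\bk{v,w}$. We have $u\notin\bk{v,w}$ if and only if some subgroup of rank at most two contains $v$ and $w$ but not $u$. We have $u\in\bk v$ if and only if $u=1$ or $u$ lies in a subgroup of rank one whose basis element equals $v^{\pm1}$. If $v$ and $w$ commute then $\bk{v,w}=\bk v\bk w$. Otherwise we use Nielsen's criterion: two elements $v,w$ of a free group with basis $h_1,h_2$ generate it if and only if $[v,w]$ is conjugate in it to $[h_1,h_2]^{\pm1}$ \cite{MKS}. So in this case $u\in\bk{v,w}$ if and only if some subgroup with basis $h_1,h_2$ contains $u,v,w$ and an element $g$ with $[v,w]=g[h_1,h_2]^{\pm1}g^{-1}$.
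\end{proof}

\subsection{Unknown submonoids of free groups}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Every finitely generated free group embeds in the given one, and the allowed conditions can confine an unknown to a finitely generated subgroup. So we may use as many generators as we please.

First we express automata by submonoids. Consider an automaton with initial state $s$ and final state $f\neq s$, whose labels take values in a free group $F_0$. Adjoin a free generator $t_p$ for each state $p$. We claim that $x\in F_0$ is the product of the labels on an accepting path if and only if $t_sxt_f^{-1}$ lies in the submonoid generated by the elements $t_pgt_q^{-1}$, one for each edge from $p$ to $q$ with label $g$. To see the nontrivial direction, take a shortest product equal to $t_sxt_f^{-1}$ and group its factors into maximal paths. No such path has trivial product, so none of the remaining letters $t_p^{\pm1}$ cancel. There is therefore only one path. We may now use rational expressions containing unknowns.

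Let $\Sigma$ be an alphabet and let $c\in\Sigma$. Let $L\subset\Sigma^*$ be the smallest language that contains $c$ and is closed under finitely many maps $z\mapsto\alpha_iz\beta_i$, with $\alpha_i\beta_i$ nonempty. We show how to express $z\in L$.

Take two more letters $\#_0,\#_1$ and unknowns $y_j\in\#_j(\Sigma^*\#_j)^*$. The factors of $y_j$ between consecutive letters $\#_j$ are its \emph{entries}. Put
\[ N_j=(\Sigma^{-1}\cup\{\#_j^{-1}\})^*,\qquad E_j=\#_j^{-1}N_j\,y_j\,N_j\#_j^{-1}. \]
An element $e$ of the free group on $\Sigma$ lies in $E_j$ if and only if $y_j=u\#_je\#_jv$ for some positive words $u,v$, that is, if and only if $e$ is an entry of $y_j$. Impose
\[ y_1\in\#_1\Big(\big(c\cup\textstyle\bigcup_i\alpha_iE_0\beta_i\big)\#_1\Big)^*,\qquad y_0\in\#_0(E_1\#_0)^*,\qquad z\in\Sigma^*,\qquad z\in E_1. \]
The letter $\#_1$ cannot cancel in the first expression, and $\#_0$ cannot cancel in the second. So every entry of $y_0$ is an entry of $y_1$, and every entry of $y_1$ is either $c$ or $\alpha_ie\beta_i$ for an entry $e$ of $y_0$. By induction on length all entries lie in $L$, and hence so does $z$. Conversely, if $z\in L$, let both $y_j$ list a derivation of $z$.

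Finally let $(u_i,v_i)$ be an instance of Post's correspondence problem. Regard the indices $i$ and the letter $c$ as new letters. The two languages given by $z\mapsto izu_i$ and by $z\mapsto izv_i$ share a word beginning with an index if and only if the instance has a solution. This is undecidable \cite{Post}.
\end{proof}

\section{Cutting a solution into blocks}\label{sec:blocks}

\subsection{Anchors and cores}

A \emph{marker} is a reduced word $m$ of even length $2r>0$. A \emph{point} of a word $w$ is an integer $i$ with $0\leq i\leq|w|$.

\begin{defn}
A point $i$ of $w$ is an \emph{anchor} if $r\leq i\leq|w|-r$ and $w[i-r,i+r)$ is $m$ or $\bar m$. It is a \emph{potential anchor} if $i<r$ or $|w|-i<r$, and a copy of $m$ or $\bar m$ centred at $i$ agrees with $w$ wherever both are defined.
\end{defn}

Suppose $w$ is a factor of $w'$. Every anchor of $w$ is an anchor of $w'$. Every anchor of $w'$ that is a point of $w$ is an anchor or a potential anchor of $w$. No potential anchor of $w$ lies between two anchors of $w$.

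If a reduced word $w$ has anchors, cutting at all of them gives $w=\lambda b_1\cdots b_k\rho$, with $k\geq0$ and $\lambda,\rho$ nonempty. The $b_i$ are \emph{blocks}. We regard blocks as letters of a new alphabet, and call the word $b_1\cdots b_k$ in that alphabet the \emph{core} of $w$. Blocks are nonempty and reduced, so $b\mapsto\bar b$ is a fixed point free involution. Taking cores commutes with the involution. For a word $u$ in blocks, $[u]$ denotes the word over $A$ that it spells.

Fix a solution $\sigma$ of a reduced system. An unknown $x$ is \emph{active} if $\sigma(x)$ has an anchor. In this case we write
\[ \sigma(x)=\lambda_x\,[\core(x)]\,\rho_x . \]
If $\psi$ assigns words in blocks to the active unknowns, we put
\[ \hat\psi(x)=\lambda_x[\psi(x)]\rho_x\ \text{ for active }x,\qquad \hat\psi(x)=\sigma(x)\ \text{ otherwise}. \]
The marker is \emph{$K$-good} if every $\sigma(x)$ has at most $K$ potential anchors.

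\subsection{The block system}

\begin{prop}\label{prop:blocks}
There is a computable function $f$ with the following property. Let $\sigma$ solve a reduced system $\sys$ of size $n$, and fix a $K$-good marker. Then there is a system $\sys'$ of size at most $f(n,K)$, over an alphabet of blocks, whose unknowns include the active unknowns, and such that:
\begin{enumerate}[(i)]
\item The parameters of $\sys'$ are the active parameters of $\sys$.
\item $\sys'$ has a solution $\sigma'$ with $\sigma'(x)=\theta(\core(x))$ for active $x$, where $\theta$ sends each block to a block that is no longer.
\item If $\psi$ solves $\sys'$ then $\hat\psi$ solves $\sys$. Moreover each constraint on $x$ has an accepting path that crosses edges labelled by active parameters at most $|\psi(x)|+1$ times if $x$ is active, and never if $x$ is not.
\end{enumerate}
\end{prop}

\begin{proof}
We first construct $\sys'$ over the alphabet of all blocks that occur in the cores, and then shrink this alphabet.

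\medskip\noindent\textbf{Equations.}
Consider an equation $x=yz$. If $x$ is inactive then so are $y$ and $z$, and nothing is required. Suppose $x$ is active. If $y$ is active then $\lambda_x=\lambda_y$ and $\core(y)$ is a prefix of $\core(x)$. The symmetric statement holds for $z$. All other anchors of $\sigma(x)$ are potential anchors of $\sigma(y)$ or $\sigma(z)$. Hence
\[ \core(x)=\core(y)\,\beta\,\core(z), \]
where inactive unknowns are omitted and $\beta$ has at most $2K+1$ letters.

Put the equation $x=y\beta z$ in $\sys'$, with the same omissions. If $\psi$ satisfies it then $\hat\psi(x)=\hat\psi(y)\hat\psi(z)$. Indeed, if $y$ and $z$ are both active then $[\beta]=\rho_y\lambda_z$. If only $y$ is active then $[\beta]\rho_x=\rho_y\sigma(z)$, and symmetrically for $z$. If neither is active then $\hat\psi(x)=\sigma(x)$.

\medskip\noindent\textbf{The graph.}
Subdivide each edge of $\Gamma$ labelled by a parameter $y$ at the interior potential anchors of $\sigma(y)$. If $y$ is active, subdivide it also at the first and last anchors of $\sigma(y)$, using two vertices even when these anchors coincide. The edge between these two vertices is a \emph{core edge}, and we label it $y$. Every other edge is \emph{constant}, and is labelled by the fixed word that it spells under $\sigma$. Call the result $\Gamma_1$. It has at most $n(K+3)$ vertices.

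The graph $\Gamma'$ of $\sys'$ has the vertices and core edges of $\Gamma_1$. It also has an edge from $u$ to $v$ labelled by a block $b$ whenever some path of constant edges from $u$ to $v$ in $\Gamma_1$ spells $b$. This gives (i).

\medskip\noindent\textbf{Constraints.}
Consider a constraint $x\in L(s,t)$ and an accepting path for $\sigma(x)$. If $x$ is inactive, every parameter on the path is inactive, so the same path accepts $\hat\psi(x)$ for any $\psi$.

Suppose $x$ is active, and view the path in $\Gamma_1$. A core edge labelled $y$ begins and ends at anchors of $\sigma(x)$, and the blocks of $\sigma(x)$ along it form $\core(y)$. Every anchor of $\sigma(x)$ outside the core edges is at a vertex. Cut the path at these vertices, once for each anchor, and at the ends of the core edges.

The first piece is a constant path from $s$ to some vertex $u$, spelling $\lambda_x$. The last is a constant path from some vertex $v$ to $t$, spelling $\rho_x$. Each other piece is a core edge or a constant path spelling one block. Put the constraint $x\in L(u,v)$ in $\sys'$. The cores satisfy it.

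Conversely, take an accepting path for $\psi(x)$ in $\Gamma'$. Replace each block edge by a constant path that spells it, and attach the first and last pieces above. We obtain a path from $s$ to $t$ in $\Gamma_1$, and therefore in $\Gamma$. It spells $\hat\psi(x)$ when the parameters have the values given by $\hat\psi$. No core edge begins where a core edge ends, so the path in $\Gamma'$ has a block edge between any two core edges. It therefore has at most $|\psi(x)|+1$ core edges. This gives (iii).

\medskip\noindent\textbf{The alphabet.}
Choose one block from each pair $\{b,\bar b\}$. The \emph{type} of a chosen block $b$ records which pairs of vertices are joined by edges labelled $b$, and which by edges labelled $\bar b$. If $b$ or $\bar b$ occurs in one of the words $\beta$, set $\theta(b)=b$. Otherwise let $\theta(b)$ be a fixed shortest chosen block of the same type. Set $\theta(\bar b)=\overline{\theta(b)}$.

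Applying $\theta$ to the cores preserves all equations and constraints, which gives (ii). Now restrict the alphabet and $\Gamma'$ to the image of $\theta$, and put the equations in standard form. The size of the result is bounded computably in terms of $n$ and $K$.
\end{proof}

\subsection{Two kinds of good marker}

A word is \emph{unbordered} if no nonempty proper prefix of it is also a suffix. The \emph{exponent of periodicity} of $\sigma$ is the largest $k$ such that the $k$th power of a nonempty word is a factor of some $\sigma(x)$.

\begin{lem}\label{lem:good}
Let $\sigma$ be a solution of a reduced system.
\begin{enumerate}[(i)]
\item A marker $pp$ with $p$ unbordered is $6$-good.
\item If $\sigma$ has exponent of periodicity at most $E$, then any marker that is a factor of some $\sigma(y)$ is $6(E+1)$-good.
\end{enumerate}
\end{lem}

\begin{proof}
Sort the potential anchors of $w=\sigma(x)$ into six classes, according to whether $m$ or $\bar m$ is used, and whether it overhangs $w$ on the left only, on the right only, or on both sides. Let $i<i'$ be in the same class and put $d=i'-i$, so that $d<r$.

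If the overhang is on one side only, then the same half of the marker occurs in $w$ at two places a distance $d$ apart. So this half has period $d$. In case (i) that is impossible. In case (ii) it gives $d>r/(E+1)$.

If the overhang is on both sides, then $w$ occurs in the marker starting at $r-i'$ and at $r-i$. The union of these two occurrences has period $d$, and it contains the positions $r-d,\ldots,r+d-1$. In case (i) this gives $p$ a border of length $d$, which is impossible. In case (ii) it gives $d>|w|/(E+1)$.

Thus a class has at most one member in case (i), and at most $E+1$ members in case (ii).
\end{proof}

\section{Bounding the periodicity}\label{sec:period}

For ordinary word equations the exponents of a period satisfy linear equations. Parameters add divisibility conditions. We will need the following fact, whose proof is the argument of Valk and Jantzen \cite{VJ}.

\begin{lem}\label{lem:dickson}
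Given an existential formula $\Psi(t_1,\ldots,t_q)$ of $(\N;0,1,+,\leq,\mid\,)$, we can compute a finite set of solutions of $\Psi$ such that every solution is coordinatewise at least one of them.
\end{lem}

\begin{proof}
Start with the empty set. By Theorem \ref{thm:BL} we can decide whether some solution lies above none of those found so far. If there is one, find it by search and add it. By Dickson's lemma this process stops.
\end{proof}

\subsection{Powers of a letter}

Fix a letter $a$. A \emph{run} of a word is a maximal nonempty factor that is a power of $a$ or a power of $\bar a$.

\begin{lem}\label{lem:letter}
There is a computable function $E_0$ with the following property. Let $\sigma$ solve a system of size at most $n$, not necessarily reduced. Then by shortening runs in the values of $\sigma$ we can obtain a solution in which every run has length at most $E_0(n)$.
\end{lem}

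\begin{proof}
Call a length \emph{visible} in any of the following cases:
\begin{itemize}
\item it is $1$;
\item it is the length of a run at the beginning or end of some $\sigma(x)$;
\item it is the length of a run formed by merging two runs in an equation $x=yz$.
\end{itemize}
List the visible lengths as $k_1=1,k_2,\ldots,k_q$. Their number is bounded in terms of $n$. Introduce variables $t_1,\ldots,t_q$, and put $k_0=t_0=0$.

For $c\in\{a,\bar a\}$, call an edge \emph{$c$-pure} if it spells a power of $c$, possibly empty. Such an edge spells a word of length $k_l$ for some $l$, and we give it weight $t_l$. For vertices $u,v$ and $0\leq i,j\leq q$, consider the condition
\begin{equation}\label{eq:run}
t=t_i+t_j+(\text{the weight of some path of $c$-pure edges from $u$ to $v$}).
\end{equation}
By Parikh's theorem, the vectors counting the edges of such paths form a computable semilinear set. The possible weights are therefore a finite union of sets $\alpha+\N\beta_1+\cdots+\N\beta_h$, where $\alpha$ and the $\beta_l$ are linear forms in $t_1,\ldots,t_q$. An element of $\N\beta_l$ is a number divisible by $\beta_l$. So (\ref{eq:run}) is an existential formula of $(\N;0,1,+,\leq,\mid\,)$.

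The \emph{type} of a length $k$ is the set of conditions (\ref{eq:run}) that hold when $t=k$ and $t_l=k_l$ for all $l$. Among the lengths of runs that are not visible, take the least one of each type that occurs. Append these to the list, to get $k_1,\ldots,k_{q'}$. Let $\Psi(t_1,\ldots,t_{q'})$ say:
\begin{enumerate}[(1)]
\item $t_1=1$, and all $t_l\geq1$;
\item $t_l=t_i+t_j$ whenever $k_l=k_i+k_j$ with $i,j,l\leq q$;
\item each $t_l$ satisfies the conditions in the type of $k_l$.
\end{enumerate}
This formula belongs to a finite list that can be computed from $n$. Let $E_0(n)$ bound all coordinates of the solutions that Lemma \ref{lem:dickson} provides for the formulas in this list. Since $(k_l)$ satisfies $\Psi$, there is a solution with $t_l\leq\min(k_l,E_0(n))$ for all $l$.

Change the length of every run of visible length $k_l$ to $t_l$. Change the length of every other run to $t_l$, where $k_l$ is the appended length of the same type. No run gets longer, and the change commutes with the involution. By (2) the equations still hold.

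Now consider an accepting path for $\sigma(x)$, and a run $c^k$ of $\sigma(x)$. If the run lies within a single edge that is not $c$-pure, then it is a run of that edge's label, and it changes in the same way there. Otherwise it consists of a final run of a label, a path of $c$-pure edges, and an initial run of a label, any of which may be absent. This is one of the conditions in the type of $k$. By (3) we can replace the $c$-pure path by another with the same endpoints, so that the run gets its new length. These replacements concern disjoint parts of the accepting path. Making all of them gives an accepting path for the new value of $x$.
\end{proof}

\subsection{Powers of a word}

A solution is \emph{shortest} if it minimizes $\sum_x|\sigma(x)|$.

\begin{prop}\label{prop:period}
There is a computable function $E$ such that a shortest solution of a reduced system of size $n$ has exponent of periodicity at most $E(n)$.
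\end{prop}

\begin{proof}
Suppose $q^k$ is a factor of $\sigma(x)$, with $q$ primitive and $k\geq4$. The lexicographically least conjugate $p$ of $q$ is unbordered \cite{Lothaire}, and $p^{k-1}$ is a factor of $\sigma(x)$.

Use the marker $pp$, which is $6$-good by Lemma \ref{lem:good}. The $k-2$ junctions of $p^{k-1}$ are anchors, and there is no other anchor between them. Indeed $p$ does not overlap itself, and an overlap of $p$ with $\bar p$ would be a nonempty reduced word fixed by the involution. So $\core(x)$ contains $k-3$ consecutive copies of the block $p$.

Take $\sys'$ and $\sigma'$ from Proposition \ref{prop:blocks}. No value of $\hat\sigma'$ is longer than the corresponding value of $\sigma$, and $\sigma'(x)$ contains the factor $\theta(p)^{k-3}$. Apply Lemma \ref{lem:letter} to $\sigma'$ and the letter $\theta(p)$, to obtain a solution $\psi$. If $k-3>E_0(f(n,6))$, then $\hat\psi$ is a strictly shorter solution of $\sys$ than $\sigma$. We may therefore take $E(n)=E_0(f(n,6))+3$.
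\end{proof}

\section{Eliminating the parameters}\label{sec:elim}

\subsection{The longest parameter}

\begin{prop}\label{prop:longest}
There is a computable function $R$ with the following property. Let $\sys$ be a solvable reduced system of size $n$ that has parameters. Then there are a parameter $y$ and a solution for which one of the following holds:
\begin{enumerate}[(i)]
\item the value of $y$ has length at most $1$;
\item every constraint has an accepting path that crosses edges labelled $y$ or $\bar y$ at most $R(n)$ times.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\sigma$ be a shortest solution, and let $y$ be a parameter whose value is longest. We may assume $|\sigma(y)|\geq2$. Put $r=\lfloor|\sigma(y)|/2\rfloor$, and take as marker the prefix of $\sigma(y)$ of length $2r$. By Proposition \ref{prop:period} and Lemma \ref{lem:good} it is $K$-good, with $K=6(E(n)+1)$. Take $\sys'$ and $\sigma'$ from Proposition \ref{prop:blocks}.

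The value of every parameter has length at most $2r+1$, and so has at most two anchors. Hence $|\sigma'(z)|\leq1$ for every parameter $z$ of $\sys'$. Add the equations $z=\sigma'(z)$, and replace each edge label $z$ by the constant $\sigma'(z)$. The resulting system is solvable and has no parameters. Its size is bounded computably in terms of $n$, and its solutions solve $\sys'$.

By Theorem \ref{thm:DGH} we can find a solution of every solvable system without parameters up to that size. So our system has a solution $\psi$ whose values have length less than a computable number $R(n)$. Since $y$ is active, Proposition \ref{prop:blocks}(iii) shows that $\hat\psi$ satisfies (ii).
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}: the algorithm}\label{sec:algorithm}

If $\sys$ has no parameters, use Theorem \ref{thm:DGH}. Otherwise form the following finite list of reduced systems, for each parameter $y$.
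\begin{enumerate}[(1)]
\item For each word $c$ of length at most $1$, add the equation $y=c$, and replace the edge labels $y$ and $\bar y$ by $c$ and $\bar c$.
\item For each constraint $x\in L(s,t)$, choose a sequence of $k\leq R(n)$ edges with labels $y_1,\ldots,y_k\in\{y,\bar y\}$. Say the $i$th edge goes from $t_{i-1}$ to $s_i$, and put $s_0=s$ and $t_k=t$. Replace the constraint by
\[ x=x_0y_1x_1\cdots y_kx_k,\qquad x_i\in L(s_i,t_i), \]
where the $x_i$ are new unknowns with reduced values. Then delete all edges labelled $y$ or $\bar y$.
\end{enumerate}
A solution of any system in the list restricts to a solution of $\sys$. If $\sys$ is solvable then, by Proposition \ref{prop:longest}, so is some system in the list. Each of them has fewer parameters than $\sys$, so the recursion terminates.\hfill\qedsymbol

\section{Prefix edges define the Fibonacci word}\label{sec:fib}

\begin{conv}
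From now on the alphabet is $\{a,b\}$, there is no involution, and prefix edges are allowed. A relation is \emph{definable} if it is a projection of the solution set of a positive Boolean combination of equations and constraints. An algorithm for conjunctions would decide emptiness of definable relations.
\end{conv}

\subsection{The golden rotation}

Let $\varphi(a)=ab$ and $\varphi(b)=a$. Put $f_{-1}=b$ and $f_n=\varphi^n(a)$, so that $f_{n+1}=f_nf_{n-1}$. The word $f_n$ ends in $a$ if and only if $n$ is even. Let $\fib=\lim f_n$ be the Fibonacci word. We call its finite factors \emph{legal}.

Let $\tau=(1+\sqrt5)/2$. We write $\zeta^*$ for the Galois conjugate of $\zeta\in\Q(\tau)$, so that $\tau^*=-1/\tau$. Define an additive map $\ell$ from words to $\Z[\tau]$ by $\ell(a)=\tau$ and $\ell(b)=1$. Then
\[ \ell(\varphi(z))=\tau\ell(z),\qquad \ell(f_n)=\tau^{n+1},\qquad |z|\leq\ell(z)\leq\tau|z|. \]

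Put $W=[-1,1/\tau)$ and $d=-1/\tau^2$. A \emph{state} $\xi\in W$ emits the letter $c=a$ if $\xi\geq d$, and $c=b$ otherwise. It then moves to $\xi+\ell(c)^*$. This is a bijection of $W$, namely a rotation. The new state is negative after $a$ and nonnegative after $b$. Let $\cod(\xi)$ be the infinite word emitted from $\xi$. The states whose words have a given prefix form an interval.

We use the following standard facts about Sturmian words and the Fibonacci substitution; see \cite[Chapter 2]{Lothaire2} and \cite{Fogg}. Here $C_0$ is an absolute constant.
\begin{enumerate}[(F1)]
\item $\cod(0)=\fib$, and the finite factors of any $\cod(\xi)$ are exactly the legal words. Every legal word of length $t$ occurs in every legal word of length at least $C_0t$.
\item If $\cod(\xi)$ and $\cod(\eta)$ share a prefix of length $t\geq1$, then $|\xi-\eta|\leq C_0/t$.
\item $\cod(\tau^{-2J}\xi)=\varphi^{2J}(\cod(\xi))$. The visits of this orbit to $\tau^{-2J}W$ are exactly the boundaries between the images of the letters.
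\item If $wa,wb,aw,bw$ are all legal, then $w$ is obtained from some $f_H$, $H\geq1$, by deleting its last two letters. For odd $H$ we have $f_H=wab$ and $f_{H-2}f_{H-1}=wba$.
\end{enumerate}
Taking $2J\in\{n-2,n-3\}$ in (F3) gives, for $n\geq4$,
\begin{equation}\label{eq:small}
|\eta|\leq\tau^{-n}\ \Longrightarrow\ \cod(\eta)\text{ begins with }f_{n-4}.
\end{equation}

A prefix edge reading a prefix $z$ of $y$ can prescribe the letter of $y$ that follows $z$. It can prescribe the class of $\ell(z)$ modulo any nonzero ideal, once the class of $\ell(y)$ has been fixed by a disjunction. We can also require $|z|\geq t_0$, by splitting off the first $t_0$ letters of $y$ and reading them separately.

\subsection{Two parsings determine the word}

For a letter $c$, let $c'$ denote the other letter.

\begin{lem}\label{lem:chain}
Let $\eta_0\in W$ be nonzero, and suppose that its forward orbit avoids $0$. Put $c=a$ if $\eta_0>0$, and $c=b$ if $\eta_0<0$. Then
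\[ \cod(\eta_0)=(z_1cc')(z_2cc')\cdots, \]
where each $z_ic'$ is a prefix of $\fib$. If the $i$th bracket ends after $s_i$ letters, then the state $\eta_i$ there has the sign of $\eta_0$, and $|\eta_i|\leq C_0/s_i$.
\end{lem}

\begin{proof}
Suppose $\eta_0>0$. Let $z_1$ be the longest common prefix of $\cod(\eta_0)$ and $\fib$, which is finite by (F2). After $z_1$ the two states are $\xi+\eta_0$ and $\xi$, with $\xi<d\leq\xi+\eta_0$. So $\fib$ continues with $b$, and $\cod(\eta_0)$ continues with $a$. Its next state lies in $[-1,-1+\eta_0)$, which is below $d$, so it then emits $b$. It arrives at $\eta_1=\xi+\eta_0-d\in(0,\eta_0)$. Now repeat.

Let $0\leq\delta\leq\eta_i$. For $h<i$, the state $\eta_h-\delta$ lies between $0$ and $\eta_h$, so it emits $z_{h+1}$. It is then at $d+\eta_{h+1}-\delta\geq d$, so it emits $ab$ and arrives at $\eta_{h+1}-\delta$. Thus $\cod(\eta_0-\delta)$ and $\cod(\eta_0)$ share $s_i$ letters, and (F2) gives the bound.

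If $\eta_0<0$, the same argument gives $\xi+\eta_0<d\leq\xi$, the letters $ba$, and $\eta_1=\xi+\eta_0-d\in[\eta_0,0)$. For the bound, use $\eta_0+\delta$ with $0\leq\delta<|\eta_i|$.
\end{proof}

\begin{prop}\label{prop:force}
For $\beta\in W\cap\Q(\tau)$, the set of prefixes of $\cod(\beta)$ is definable.
\end{prop}

\begin{proof}
Choose an integer $N\geq1$ with $N\beta\in\Z[\tau]$. For a word $u$, put
\[ \zeta(u)=\beta^*+\ell(u),\qquad Q(u)=N^2\zeta(u)\zeta(u)^*\in\Z. \]
If $u$ is a prefix of $\cod(\beta)$, then $\zeta(u)^*$ is the state after $u$. For long $u$ we have $\zeta(u)>0$, so this state is nonzero.

Choose such long prefixes $u_a$ and $u_b$, with positive and negative state respectively. Lemma \ref{lem:chain} gives two \emph{model parsings}
\[ \cod(\beta)=u_c(z_1cc')(z_2cc')\cdots,\qquad c\in\{a,b\}. \]
By the bound in that lemma, there is an integer $M$ such that, for prefixes $u$ ending at the end of a bracket, $0<Q(u)<M$ when $c=a$, and $-M<Q(u)<0$ when $c=b$. Let $I_a$ and $I_b$ be the corresponding sets of residues modulo $2M$. They are disjoint.

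We impose the following conditions on an unknown $x$. If $\beta=0$, let $y$ denote $x$ itself. Otherwise let $y$ be a prefix of $\fib$, which is definable by the case $\beta=0$. For each $c$, require a parsing
\begin{equation}\label{eq:parse}
x=u_c(z_1cc')\cdots(z_kcc')\,z
\end{equation}
in which $z$ and all $z_ic'$ are prefixes of $y$, and $Q(u)\in I_c$ modulo $2M$ at the end of each bracket. This residue depends only on $\ell(u)$ modulo $2M$, so (\ref{eq:parse}) is a constraint with prefix edges.

Arbitrarily long prefixes of $\cod(\beta)$ satisfy these conditions. Indeed the brackets become long, so we can avoid stopping between the two final letters of a bracket in either parsing. It remains to show that every solution is a prefix of $\cod(\beta)$. Taking prefixes of solutions then proves the proposition.

Suppose $x$ first differs from $\cod(\beta)$ at position $t$, where $\cod(\beta)$ has the letter $e$ and $x$ has $e'$. Comparing $x$ with $y$ inside a bracket, up to position $t$, uses only letters of $y$ that agree with $\fib$. This holds also when $y=x$, because $u_c$ is nonempty.

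Each $z_i$ in (\ref{eq:parse}) is a maximal match with $y$. So the parsing (\ref{eq:parse}) reproduces every model bracket whose mismatch comes before $t$, including the letter after the mismatch. Consider the first model bracket whose mismatch does not come before $t$. There are two possibilities.
\begin{itemize}
\item Its mismatch is at $t$. Then $e=c$.
\item Its mismatch is after $t$. Then $x$ mismatches $y$ at $t$, so (\ref{eq:parse}) has a bracket ending with $cc'$ at positions $t,t+1$. Hence $e'=c$.
\end{itemize}
The first possibility must hold for $c=e$, and the second for $c=e'$. With $u=x[0,t)$ we get $Q(uee')\in I_e$ and $Q(ue'e)\in I_{e'}$. But these two numbers are equal, which is a contradiction.
\end{proof}

\section{A counter carried by the cuts}\label{sec:counter}

We will parse a word into pieces so that a short piece can never be followed by a much longer one. The logarithm of the length of the current piece then serves as a counter, which may lose value but cannot gain it unnoticed.

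\subsection{Weights}

For a word $z$, let $S(z)$ be the sum of $(-1)^i$ over the positions $i$ of the letter $a$, and let $\varepsilon(z)=(-1)^{|z|}$. Put $S_j=S\circ\varphi^j$ and $\varepsilon_j=\varepsilon\circ\varphi^j$. Then
\[ S_j(zz')=S_j(z)+\varepsilon_j(z)S_j(z'), \]
so $(S_j,\varepsilon_j)$ is a homomorphism to the infinite dihedral group. The recursion for $f_n$ gives
\[
\begin{array}{c|rrrrrrrr}
n&-1&0&1&2&3&4&5&6\\\hline
S(f_n)&0&1&1&2&1&-1&0&1\\
\varepsilon(f_n)&-&-&+&-&-&+&-&-
\end{array}
\]
Hence $(S_j,\varepsilon_j)$ has period $6$ in $j$, and $|S_j(f_n)|\leq2$ for all $j$ and $n$.

A legal word has the form $u\varphi(z')v$, with $z'$ legal and $|u|,|v|\leq1$. By iteration, a legal word $z$ is a product of $O(\log(|z|+2))$ words $f_n$. Therefore
\begin{equation}\label{eq:log}
|S_j(z)|=O(\log(|z|+2))\quad\text{for legal }z,\text{ uniformly in }j.
\end{equation}

\subsection{Pieces}

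Fix a multiple $p$ of $12$ that is sufficiently large in terms of $C_0$. For $n\geq0$, let $k\in\{0,\ldots,p-1\}$ be its residue modulo $p$, and put
\[ \pi_n=f_{n-p}f_{n-2p}\cdots f_k,\qquad \gamma_n=\frac{(\tau^*)^{n+1}}{1-\tau^{-p}},\qquad \mathbf r_k=\cod(\gamma_k). \]
The word $\pi_n$ is empty if $n<p$. For $n\geq p$ it is a prefix of $f_{n-p+1}$, by induction. We have $\tau^{-n-1}\leq|\gamma_n|\leq\tau^{-n}$. Summing a geometric series and using (\ref{eq:small}), we get
\begin{equation}\label{eq:gamma}
\gamma_n+\ell(\pi_n)^*=\gamma_k,\qquad \cod(\gamma_n)=\pi_n\mathbf r_k .
\end{equation}

\begin{defn}
A triple of integers $(n,m,n')$ is \emph{admissible} if $n'-m$ is odd and both $n$ and $n'$ are within $4$ of $m+p/2$. If also $m\geq p$, the \emph{piece} $g(n,m,n')$ is the word defined by
\[ \pi_n\,g(n,m,n')=f_m\pi_{n'}. \]
\end{defn}

This makes sense because $\pi_n$ is a prefix of $f_m$. The right side is a prefix of $f_{m+1}$, and hence of $f_{n-4}$. By (\ref{eq:small}) and (\ref{eq:gamma}), the piece is therefore a prefix of $\mathbf r_k$. Its length lies between $\tau^{m-1}$ and $\tau^{m+2}$.

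For a word $g$ and residues $k,k'\in\{0,\ldots,p-1\}$, put
\[ u(g,k,k')=(\tau^p-1)\ell(g)-\tau^{k+1}+\tau^{k'+1}. \]
We have $(\tau^p-1)\ell(\pi_n)=\tau^{n+1}-\tau^{k+1}$. So for all $n,n'\geq0$ with residues $k,k'$,
\begin{equation}\label{eq:u}
u(g,k,k')=(\tau^p-1)\big(\ell(\pi_ng)-\ell(\pi_{n'})\big)-\tau^{n+1}+\tau^{n'+1}.
\end{equation}
For the piece $g(n,m,n')$ this equals
\[ u_0(n,m,n')=(\tau^p-1)\tau^{m+1}-\tau^{n+1}+\tau^{n'+1}. \]
The numbers $\tau^{-m}u_0(n,m,n')$, for admissible triples, form a finite set.

\subsection{The zero test}

We use four more integers, chosen in this order and each sufficiently large: $t_0$, then $\kappa\geq16$, then $D$, and then a multiple $K$ of $2p$. Constants denoted by $C$ depend only on $p$. Both $\varepsilon_j(\pi_n)$ and $S_j(f_n)$ depend only on $n$ modulo $K$.

Let $w$ be an unknown such that $wabw$ and $wbaw$ are legal and $\ell(wab)\equiv\tau^2$ modulo $4$. This is definable by Proposition \ref{prop:force}. The order of $\tau$ modulo $4$ is $6$. So by (F4), there is $H\equiv1\pmod 6$ such that
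\[ U=wab=\varphi^{H-1}(ab),\qquad V=wba=\varphi^{H-1}(ba). \]
Every such $H\geq1$ is possible, since $abab$ and $baab$ are legal.

For $0\leq k<p$, let $y_k$ be an unknown that is a prefix of $\mathbf r_k$ and has three disjoint occurrences in $w$. Then $|y_k|\leq|w|/3$.

For $j\in\{0,1\}$ and each choice of sign, we define an automaton $\aut_j^\pm$. Its states are the triples $(n,e,R)$ with $n\in\Z/K$, $e\in\{1,-1\}$, and $R$ an integer with $|R|\leq3\kappa$.

A transition from $(n,e,R)$ chooses an admissible triple $(n,m,n')$, up to a common shift by a multiple of $K$. Let $k,k'$ be the residues of $n,n'$ modulo $p$. The transition reads a prefix $g$ of $y_k$ such that $|g|\geq t_0$ and
\begin{equation}\label{eq:check}
u(g,k,k')\equiv u_0(n,m,n')\pmod{\tau^K-1}.
\end{equation}
It moves to $(n',e\,\varepsilon_j(g),R+\Delta)$, where
\[ \Delta=\pm\,e\,\varepsilon_j(\pi_n)S_j(f_m)-\kappa(n'-n). \]
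A path is accepting if it starts and ends at the same state, and this state has the form $(n,1,0)$.

For $x\in\{U,V\}^+$, let $Z_j(x)$ be the definable condition that there are words $v,Y$ with $vY=xv$, such that both $\aut_j^+$ and $\aut_j^-$ accept $Y$.

\begin{prop}\label{prop:sound}
If $Z_j(x)$ holds then $S_j(x)=0$.
\end{prop}

\begin{proof}
Let $Y=g_1\cdots g_L$ be a parsing accepted by $\aut_j^\pm$. Then $\varepsilon_j(Y)=1$ and $\sum\Delta_i=0$. We will show that $\pm S_j(Y)\geq0$. Using both signs gives $S_j(Y)=0$, and then $S_j(x)=0$ because $x$ and $Y$ are conjugate.

Repeat $Y$ and its parsing periodically in both directions. A factor of this periodic word of length at most $|w|$ lies in $wabw$ or $wbaw$, and so is legal. Let $\Sigma(P)=S_j(Y^\infty[0,P))$ for $P\geq0$, and extend $\Sigma$ to $\Z$ by the identity $\Sigma(P+|Y|)=\Sigma(P)+S_j(Y)$.

Say $g_i$ is a prefix of $\mathbf r_{k_i}$, has length $t_i$, and starts at $P_i$. Its \emph{level} is the integer $\nu_i\equiv k_i\pmod p$ with
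\[ \nu_i-3p/4\leq\log_\tau t_i<\nu_i+p/4 . \]
Put $A_i=P_i-|\pi_{\nu_i}|$, and note that $|\pi_{\nu_i}|<t_i$. We claim that
\begin{equation}\label{eq:step}
\pm\big(\Sigma(A_{i+1})-\Sigma(A_i)\big)-\kappa(\nu_{i+1}-\nu_i)\geq\Delta_i .
\end{equation}
Summing over one period then gives $\pm S_j(Y)\geq0$.

Fix $i$. The factor from $\min(A_i,A_{i+1})$ to $P_{i+2}$ has length at most $|w|$, so some orbit emits it. For $h\in\{i,i+1\}$, let $\xi_h$ be the state of this orbit at $P_h$. By (F2), $|\xi_h-\gamma_{k_h}|\leq C_0/t_h$. By (\ref{eq:gamma}), the number $\eta_h=\xi_h-\ell(\pi_{\nu_h})^*$ therefore satisfies
\begin{equation}\label{eq:eta}
|\eta_h|\leq(C_0+1)\,\tau^{-\nu_h+3p/4}\leq\tau^{-(\nu_h-p+5)}.
\end{equation}
By (\ref{eq:small}), the state $\eta_h$ emits $\pi_{\nu_h}$ and arrives at $\xi_h$. The rotation is a bijection, so $\eta_h$ is the state at $A_h$, and $\pi_{\nu_h}$ is the factor from $A_h$ to $P_h$.

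\medskip\noindent\textbf{Case 1:} \emph{$\nu_{i+1}<\nu_i-D$.}
Put $\delta=\nu_i-\nu_{i+1}$. We have $0<A_{i+1}-A_i\leq C\tau^{\nu_i}$. By (\ref{eq:eta}), both $\eta_i$ and $\eta_{i+1}$ lie in $\tau^{-2J}W$ for some $J\geq0$ with $2J\geq\nu_{i+1}-C$. By (F3), the factor from $A_i$ to $A_{i+1}$ is $\varphi^{2J}(z)$, with $z$ legal and $|z|\leq C\tau^\delta$.

By (\ref{eq:log}), the left side of (\ref{eq:step}) is at least $(\kappa-C)\delta$. This is at least $\kappa D/2$ for large $\kappa$. Since $\Delta_i\leq2+8\kappa$, the inequality (\ref{eq:step}) holds for large $D$.

\medskip\noindent\textbf{Case 2:} \emph{$\nu_{i+1}\geq\nu_i-D$.}
We first show that $g_i$ is a piece. Put $u=u(g_i,k_i,k_{i+1})$. By definition $|u|\leq C\tau^{\nu_i}$. Apply (\ref{eq:u}) with $\nu_i$ and $\nu_{i+1}$. The conjugate of the term in large parentheses is $\eta_{i+1}-\eta_i$, so (\ref{eq:eta}) gives $|u^*|\leq C\tau^{D-\nu_i}$. Thus $\alpha=\tau^{-\nu_i}u$ lies in a finite subset of $\Z[\tau]$ that does not depend on $K$.

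Condition (\ref{eq:check}) can be written as $\tau^s\alpha\equiv\alpha_0$, where $\alpha_0=\tau^{-m}u_0(n,m,n')$, $s\equiv\nu_i-m\pmod K$ and $|s|\leq K/2$. The norm of $\tau^s\alpha-\alpha_0$ is $O(\tau^{K/2})$. The norm of $\tau^K-1$ has absolute value at least $\tau^K-2$. So for large $K$ the congruence is an equality.

After shifting the triple by a multiple of $K$, we therefore have $u=u_0(n,m,n')$. Since $t_i\geq t_0$, we have $m\geq p$. Now $g_i$ and $g(n,m,n')$ are prefixes of $\mathbf r_{k_i}$ with the same value of $\ell$, so they are equal. The length of a piece shows that $\nu_i=n$.

Next we bound the following level. The factor from $A_i$ to $P_{i+1}$ is $f_m\pi_{n'}$. Let $\eta$ be the state at the end of this $f_m$. It is negative if $m$ is even, and nonnegative if $m$ is odd. Since $n'-m$ is odd, $\gamma_{n'}$ has the opposite sign. By (\ref{eq:gamma}),
\[ C_0/t_{i+1}\geq|\xi_{i+1}-\gamma_{k_{i+1}}|=|\eta-\gamma_{n'}|\geq\tau^{-n'-1}. \]
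So $\log_\tau t_{i+1}<n'+p/4$, and $\nu_{i+1}=n'-qp$ for some integer $q\geq0$.

The factor from $A_i$ to $A_{i+1}$ is then $f_mf_{n'-p}\cdots f_{n'-qp}$. Its first term contributes $e\,\varepsilon_j(\pi_n)S_j(f_m)$ to $\Sigma$, where $e$ is the sign held by the automaton before reading $g_i$. The other terms contribute at most $2q$ in absolute value. So the left side of (\ref{eq:step}) is at least $\Delta_i-2q+\kappa qp\geq\Delta_i$.
\end{proof}

\begin{prop}\label{prop:complete}
Let $X\in\{ab,ba\}^+$ satisfy $S_j(X)=0$ and $\varepsilon_j(X)=1$. For all sufficiently large $H\equiv1\pmod6$, the prefixes $y_k$ of length $\lceil\tau^{3H/4+2}\rceil$ satisfy their constraints, and $Z_j(\varphi^{H-1}(X))$ holds.
\end{prop}

\begin{proof}
The constraints on the $y_k$ hold by (F1). Put $G=H-1$ and $x=\varphi^G(X)$. For $0\leq\mu\leq G$, the expression $x=\varphi^\mu(\varphi^{G-\mu}(X))$ cuts $x$ into \emph{$\mu$-tiles}, each equal to $f_\mu$ or $f_{\mu-1}$. Their endpoints are the \emph{$\mu$-points}. Each $(\mu+1)$-tile consists of one or two $\mu$-tiles. So a prefix of $x$ ending at a $\mu$-point is a product of at most $|X|+G$ words $f_n$.

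Put $\mu_1=G/2$. Choose $n_1\in\{\mu_1+p/2,\mu_1+p/2+1\}$ so that $f_{n_1}$ and $x$ end in different letters. Fix a sign, and put
\[ \Sigma(P)=\pm\,\varepsilon_j(\pi_{n_1})S_j(x[0,P)). \]
Then $|\Sigma(P)|\leq2(|X|+G)$ at every $\mu$-point.

We traverse $x$, starting from $P=0$ and $\mu=\mu_1$. At each step, put $\delta=\Sigma(P)-\kappa(\mu-\mu_1)$ and do the following.
\begin{enumerate}[(1)]
\item If $\delta<-\kappa$, decrease $\mu$ by $1$. If $\delta>\kappa$ and $P$ is a $(\mu+1)$-point, increase $\mu$ by $1$.
\item Read the next $\mu$-tile.
\end{enumerate}
A tile changes $\delta$ by at most $2$, and an increase of $\mu$ is delayed by at most one tile. Hence $|\delta|\leq\kappa+4\leq2\kappa$ throughout. For large $G$ it follows that
\[ |\mu-\mu_1|\leq2+2(|X|+G)/\kappa\leq G/4 . \]
So $\mu$ stays in the range where the tiles are defined. At the end of $x$ we have $\Sigma=0$, and hence $|\mu-\mu_1|\leq2$.

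Let $x=f_{m_1}\cdots f_{m_L}$ be the resulting factorization, with the $i$th tile read at $\mu=\mu_i$. For $1<i\leq L$, choose $n_i\in\{\mu_i+p/2,\mu_i+p/2+1\}$ with $n_i-m_{i-1}$ odd. Put $n_{L+1}=n_1$. All triples $(n_i,m_i,n_{i+1})$ are admissible. For large $H$, their pieces $g_i$ have length at least $t_0$ and are prefixes of the appropriate $y_k$.

The word $Y=g_1\cdots g_L$ satisfies $\pi_{n_1}Y=x\pi_{n_1}$, so it does not depend on the sign. If the $i$th tile starts at $P$, then just before reading $g_i$ the automaton holds
\[ R=\Sigma(P)-\kappa(n_i-n_1). \]
This is at most $3\kappa$ in absolute value, and it returns to $0$ at the end. Thus $\aut_j^\pm$ accepts $Y$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:D}}

Put $P=UU$, $P'=VV$, $Q=UV$ and $Q'=VU$. These four words have $\varepsilon_0=\varepsilon_1=1$. Since $6$ divides $H-1$, their weights $(S_0,S_1)$ are
\[ (2,0),\qquad(-2,0),\qquad(0,2),\qquad(0,-2) \]
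respectively. We declare that $Z_j$ holds for the empty word.

Represent $n\in\N$ by an unknown with value $P^n\in P^*$. The constant $1$ and addition are expressed by equations. To express $l=mn$, we ask for words
\[ x\in(P^mQ)^*,\qquad z\in(P'Q')^*,\qquad z'\in(P')^* \]
such that
\[ Z_0(P^nz),\qquad Z_1(xz),\qquad Z_0(xz'),\qquad Z_0(P^lz'). \]
By Proposition \ref{prop:sound}, these four conditions give in turn $z=(P'Q')^n$, $x=(P^mQ)^n$, $z'=(P')^{mn}$ and $l=mn$.

In this way a Diophantine equation over $\N$ is translated into a definable condition, every solution of which gives a solution of the equation. Conversely, a solution of the equation determines finitely many words $X$ to be tested, and these do not depend on $H$. By Proposition \ref{prop:complete} all the tests succeed together once $H$ is large. Solvability of Diophantine equations over $\N$ is undecidable \cite{Matiyasevich}, and the theorem follows.\hfill\qedsymbol

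\end{document}
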